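\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[scale=0.8]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{NN}[thm]{}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\sZ}{{}^*\mathbb Z}
\newcommand{\bM}{\mathbf M}
\newcommand{\fM}{\mathfrak M}
\newcommand{\K}{\mathcal K}
\newcommand{\F}{\mathcal F}
\newcommand{\ep}{\epsilon}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ad}{\operatorname{Ad}}

\begin{document}

\title{Approximate homomorphisms into matrix algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be a unital separable nuclear C*-algebra whose quotients satisfy the
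Universal Coefficient Theorem, and let $\phi,\psi$ be unital homomorphisms
from $A$ to a norm ultraproduct of matrix algebras. We show that $\phi$ and
$\psi$ are unitarily equivalent if and only if $\phi(a)$ and $\psi(a)$ have
asymptotically the same eigenvalue list for every self-adjoint matrix $a$ over
$A$, and the two maps agree on $K_0(A/\ker\phi;\Z/r)$ for all $r$. No fullness
is assumed. We then determine, for any number of variables, which almost
commuting self-adjoint matrices are close to commuting ones, uniformly in the
size of the matrices. For three matrices $H_1,H_2,H_3$ the only obstruction is
one real number, read off from the two middle eigenvalues of the matrices
$\sum_j(H_j-x_j)\otimes\sigma_j$, $x\in\R^3$, where the $\sigma_j$ are the
Pauli matrices.
\end{abstract}

\maketitle

\section{Introduction}

Let $x$ and $y$ be self-adjoint $k\times k$ matrices, with eigenvalues
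$\lambda_j(x)$ and $\lambda_j(y)$ listed in increasing order. By a theorem of
Weyl, the distance between their unitary orbits is
$\max_j|\lambda_j(x)-\lambda_j(y)|$. This is a uniqueness theorem for
homomorphisms from the functions on an interval into $M_k$. Its estimate
depends neither on $k$ nor on the way the eigenvalues are distributed.

For more general C*-algebras, uniqueness theorems are the basis of the Elliott
program. Lin and Niu \cite{LN} showed that unital monomorphisms from an
AH-algebra into a simple $\mathcal Z$-stable algebra of rational tracial rank
at most one are determined, up to approximate unitary equivalence, by $KL$,
traces and the map on $U/CU$. Carri\'on, Gabe, Schafhauser, Tikuisis and White
\cite{CGSTW} extended this to nuclear domains satisfying the Universal
Coefficient Theorem (UCT) and to general finite simple nuclear
$\mathcal Z$-stable codomains. Hua and White \cite{HW} treated ultraproducts of
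finite factors, matrix algebras included; see also \cite[Theorem 3.16]{ELN}.

Unlike Weyl's theorem, these results need the maps to be large everywhere. For
$C(X)$, one fixes a function $\Delta$ and asks that every ball of radius $a$
have measure at least $\Delta(a)$ (see \cite{Lin17} and
\cite[Theorem 4.2]{LN}). For maps into an ultraproduct, one asks that the map
be full. This costs nothing for an embedding into a fixed simple algebra. It
is a serious restriction for almost multiplicative maps into $M_k$ as $k$
varies, because different parts of the spectrum may then have multiplicities
of different orders of magnitude. Without it, traces and $K$-theory no longer
suffice, as Gong and Lin observed \cite{GL} (see \ref{example}).

The problem of almost commuting matrices is of this kind. Lin \cite{Lin97}
proved that two almost commuting self-adjoint matrices are close to commuting
ones, uniformly in their size (see also \cite{FR}). The statement fails for
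two unitaries and for three self-adjoint matrices \cite{Voi83,Dav,Choi}. For
two-dimensional spaces such as the sphere and the torus, the $K$-theoretic
obstruction is the only one \cite{GL,ELP,HL}. Enders and Shulman \cite{ES}
found the finite dimensional spaces for which there is never an obstruction.
In higher dimensions there are results under largeness hypotheses, and results
which allow an auxiliary representation to be added (for groups, see
\cite{Wil}). To our knowledge, a complete set of obstructions was not known
even for three self-adjoint matrices.

The question is then: when are two arbitrary approximate homomorphisms into
matrix algebras approximately unitarily equivalent?

In this paper we show that Weyl's invariant gives the answer, once it is
applied to all matrices over the domain. Let $A$ be unital, separable and
nuclear, and suppose that its quotients satisfy the UCT. This covers, for
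instance, all type I algebras and all ASH-algebras. Let
$\phi,\psi:A\to\prod_\omega M_{k_n}$ be unital homomorphisms, represented by
sequences $(\phi_n)$ and $(\psi_n)$ of self-adjoint maps. We prove (Theorem
\ref{main}) that $\phi$ and $\psi$ are unitarily equivalent if and only if
$$
\lim_{n\to\omega}\max_j|\lambda_j(\phi_n(a))-\lambda_j(\psi_n(a))|=0
\quad\text{for all } a=a^*\in M_N(A),\ N\ge1,
$$
and
$$
\phi_*=\psi_*:K_0(A/\ker\phi;\Z/r)\to\Z/r\quad\text{for all } r\ge2.
$$
The second condition may be omitted if $K_1(A/\ker\phi)$ is torsion free.

A natural next question is which equivalence classes contain a sequence of
genuine homomorphisms. We answer it for $C(X)$, where $X$ is any compact
metric space (Theorem \ref{comm}). Taking $X=[-1,1]^d$ gives the form of Lin's
theorem which holds for $d$ matrices. For $d=3$ it is especially simple. Given
self-adjoint contractions $H_1,H_2,H_3\in M_k$, put
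\begin{equation}\label{gamma}
L_x=\sum_{j=1}^3(H_j-x_j)\otimes\sigma_j\in M_{2k},\qquad
\gamma(H)=\sup_{x\in\R^3}\max\{0,\ \lambda_k(L_x),\ -\lambda_{k+1}(L_x)\}.
\end{equation}
The matrix $L_x$ is Loring's spectral localizer \cite{Lor}, and the use of a
signature as an obstruction goes back to Choi \cite{Choi}. Weyl's inequality
shows that $H$ has distance at least $\gamma(H)/3$ from every commuting
triple. We prove the converse (Theorem \ref{three}): if the commutators and
$\gamma(H)$ are small, then $H$ is close to a commuting triple, uniformly in
$k$.

The proof uses the fact that the ideals of an ultraproduct of matrix algebras
are totally ordered, by rate of growth of rank. For a given finite set and
tolerance, only finitely many rates matter. At each of them the traces are
matched by Connes' theorem. Between consecutive rates there remains an index,
which turns out to be a difference of eigenvalue counts. When these indices
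vanish, the two maps become equivalent after a further map is added. The added
map is then fitted into a part of the space on which the two maps were
arranged to coincide.

Several ingredients are borrowed. The separation of a tracial part from a
$KK$-theoretic part follows Lin's tracial approximation and Schafhauser's
trace-kernel method \cite{Sch}. The stable uniqueness theorem is due to Lin
\cite{Lin02} and Dadarlat and Eilers \cite{DE}. Lemma \ref{absorb} adapts
Voiculescu's theorem \cite{Voi76} and the excision argument of Matui and Sato
\cite{MS}. What is new is the treatment of all rates of growth together, and
the resulting invariant.

\section{Preliminaries}

\begin{NN}\label{ultra}
Fix a free ultrafilter $\omega$ on $\mathbb N$ and a separable infinite
dimensional Hilbert space $\mathcal H$. We will enlarge $\mathcal H$ without
changing notation. Put $\fM=\prod_\omega B(\mathcal H)$ and
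$E=\prod_\omega\K(\mathcal H)$. Given positive integers $k_n$, identify
$\bM=\prod_\omega M_{k_n}$ with a corner $pEp$. The algebra $E$ and its
hereditary subalgebras have real rank zero and stable rank one. Projections in
$E$ are compared by their ranks, which lie in the ultrapower $\sZ$ of $\Z$.
The rank of $p$ is $k=(k_n)$.

For an ideal $J$ of $E$, the ranks of the projections in $J$ generate a convex
subgroup $G(J)$ of $\sZ$. A projection lies in $J$ exactly when its rank lies
in $G(J)$. Since $J$ is an inductive limit of ultraproducts of matrix
algebras, $K_0(J)=G(J)$ and $K_1(J)=0$. Hence, for ideals $J\subset J'$,
$$
K_0(J'/J)=G(J')/G(J),\qquad K_1(J'/J)=0 .
$$
If $J\neq0$, then $\Z\subset G(J)$. Division with remainder then shows that
$G(J')/G(J)$ is divisible and that $G(J)/rG(J)=\Z/r$.
\end{NN}

\begin{defn}\label{scale}
A \emph{scale} is a positive element $c=(c_n)$ of $\sZ$. Write $c\ll c'$ if
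$\lim_\omega c_n/c_n'=0$. For $x\in\fM$ and $y\in E_+$, put
$$
\|x\|_c=\lim_\omega\inf_{z}\Big(\|x_n-z\|+\frac{\rank z}{c_n}\Big),\qquad
\tau_c(y)=\sup_{\ep>0}\lim_\omega\frac{\Tr((y_n-\ep)_+)}{c_n}.
$$
The function $\|\cdot\|_c$ is subadditive, is dominated by the norm, and does
not increase under multiplication by contractions. The function $\tau_c$ is a
lower semicontinuous trace. Put
$$
J_c=\{x:\|x\|_c=0\}=\{x\in E:\tau_c(x^*x)=0\},\qquad G_c=G(J_c),
$$
and let $I_c$ be the ideal of $E$ generated by a projection of rank $c$. An
element $y\in E_+$ lies in $I_c$ if and only if $\tau_c((y-\ep)_+)<\infty$ for
all $\ep>0$. We have $J_c\subset I_c$, and $I_c\subset J_{c'}$ when $c\ll c'$.

If $f\in I_c\setminus J_c$ is a projection, then $fEf/fJ_cf$ is a tracial
ultraproduct of matrix algebras. On its bounded sets, $\|\cdot\|_c$ and the
$2$-norm have the same Cauchy sequences and the same limits. For $c=1$ we have
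$J_c=0$ and $G_c=0$, and $I_c$ is an algebra of compact operators.
\end{defn}

\begin{NN}\label{test}
We use Kirchberg's $\ep$-test \cite[Lemma A.1]{Kir}. Let $X_n$ be nonempty
sets and let $f^j_n:X_n\to[0,\infty]$, $j\in\mathbb N$. Suppose that any
finitely many of the numbers $\lim_\omega f_n^j(x_n)$ can be made arbitrarily
small by a choice of $(x_n)$. Then they can all be made zero.

The test applies to countably many conditions $\|x\|=0$ or $\|x\|_c=0$, where
$x$ is an expression in bounded unknowns. It has two standard consequences.
\begin{enumerate}
\item If $S\subset J_c$ and $T\subset\fM$ are separable, there is a positive
contraction $e\in J_c$ which commutes with $T$ and acts as a unit on $S$.
(Apply the test to a quasicentral approximate unit.)
\item A countable system of linear equations which is finitely solvable in
$G_c$ is solvable in $G_c$. Hence every pure extension of a countable abelian
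group by $G_c$ splits.
\end{enumerate}
\end{NN}

\begin{thm}[Connes \cite{Con}; see \cite{Sch}]\label{connes}
Two unital homomorphisms from a separable unital nuclear C*-algebra to a
tracial ultraproduct of matrix algebras are unitarily equivalent if they
induce the same trace.
\end{thm}

\begin{thm}[Proposition 4.2 of \cite{KR}]\label{cone}
Let $A$ be separable and nuclear. Let $\mathcal C$ be a convex cone of
completely positive maps $A\to A$ which contains
$a\mapsto\sum_{i,j}b_i^*T(a_i^*aa_j)b_j$ and $a\mapsto b^*T(a)b$ whenever
$T\in\mathcal C$ and $a_i,b_i,b\in A$. Suppose that each $a\in A_+$ lies in
the closed ideal generated by $\{T(a):T\in\mathcal C\}$. Then $\mathrm{id}_A$
is in the point-norm closure of $\mathcal C$.
\end{thm}

The next statement combines the stable uniqueness theorem with Kasparov's
theorem that scalar representations of a nuclear algebra are absorbing.

\begin{thm}[Section 3 of \cite{DE}, and \cite{Kas}]\label{stable}
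Let $C$ be separable and nuclear, let $D$ be separable, and let
$\alpha,\beta:C\to M(D)$ be homomorphisms with $(\alpha-\beta)(C)\subset D$
and $[\alpha,\beta]=0$ in $KK(C,D)$. Let $\pi$ be a faithful representation of
$C$ on $\ell^2$ of infinite multiplicity, with an infinite dimensional zero
summand. Then there are unitaries $u_j\in1+D\otimes\K(\C\oplus\ell^2)$ with
$$
\|u_j(\alpha(x)\oplus(1\otimes\pi(x)))u_j^*-\beta(x)\oplus(1\otimes\pi(x))\|\to0
\quad\text{for all } x\in C .
$$
\end{thm}

\begin{NN}\label{uct}
For nonseparable $D$, let $KK(C,D)$ be the direct limit of the groups
$KK(C,D_0)$ over the separable subalgebras $D_0\subset D$. If $C$ is separable
and satisfies the UCT \cite{RS}, and $K_1(D)=0$, there is an exact sequence
$$
0\to\mathrm{Ext}(K_1(C),K_0(D))\to KK(C,D)\to\mathrm{Hom}(K_0(C),K_0(D))\to0 .
$$
An element of the subgroup on the left which induces zero on all the groups
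$K_0(C;\Z/r)$ is a pure extension \cite{DL}.
\end{NN}

\section{Counting maps}

From now on, $A$ is a unital separable nuclear C*-algebra and
$\phi,\psi:A\to\bM$ are unital homomorphisms. Their matrix amplifications are
denoted by the same letters. For a scale $c$, put $A_c=\phi^{-1}(I_c)$. If
$\tau_c\circ\phi=\tau_c\circ\psi$, then $I_c$ has the same preimage under
$\phi$ and $\psi$, and so does $J_c$.

\begin{defn}
We call $\phi$ and $\psi$ \emph{isospectral} if, for every self-adjoint
$a\in M_N(A)$,
$$
\lim_\omega\max_j|\lambda_j(x_n)-\lambda_j(y_n)|=0,
$$
where $(x_n)$ and $(y_n)$ are self-adjoint representatives of $\phi(a)$ and
$\psi(a)$. By Weyl's inequality, the choice of representatives is irrelevant.
\end{defn}

\begin{defn}\label{count}
Let $a\in M_N(A)$ be self-adjoint, and let $t\in\R$ be outside the spectrum of
its image $\bar a$ in $M_N(A/A_c)$. Near $t$, the functional
$f\mapsto\tau_c(\phi(f(a)))$ is a finite measure. The pair $(a,t)$ is
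\emph{$c$-regular} if this measure has no atom at $t$. This excludes only
countably many $t$ outside the spectrum of $\bar a$.

Let $(a,t)$ be $c$-regular and let $(x_n)$ represent $\phi(a)$. Since there is
no atom,
\begin{equation}\label{thin}
\big(\#\{j:|\lambda_j(x_n)-t|\le\delta_n\}\big)_n\in G_c
\quad\text{whenever }\lim_\omega\delta_n=0 .
\end{equation}
Put $\chi_\phi=(1_{(t,\infty)}(x_n))_n$. Let $f_j:\R\to[0,1]$ be continuous
functions which agree with $1_{(t,\infty)}$ outside shrinking neighbourhoods
of $t$. For the same reason,
\begin{equation}\label{ramp}
\|\chi_\phi-\phi(f_j(a))\|_c\to0 .
\end{equation}
Thus $\chi_\phi$ is well defined modulo $J_c$. The \emph{count} of $(a,t)$ is
$$
n_\phi(a,t)=\rank\chi_\phi\in\sZ/G_c .
$$
\end{defn}

\begin{defn}\label{agree}
A \emph{chain} is a list of scales $1=c_1\ll c_2\ll\dots\ll c_m=k$. (If $k$ is
finite, the only chain is $c_1=1$.) We write $I_i$, $J_i$, $G_i$, $\tau_i$,
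$A_i$ for the objects attached to $c_i$, and say $i$-regular for
$c_i$-regular. Note that $J_1=0$ and $A_m=A$.

Suppose that $\phi$ is injective. We say that $\psi$ \emph{agrees with $\phi$
along the chain} if the following hold.
\begin{enumerate}
\item $\tau_i\circ\phi=\tau_i\circ\psi$ for all $i$.
\item For each $i<m$, the group $K_0(A/A_i)$ is generated by classes
$[1_{(t,\infty)}(\bar a)]$ of $i$-regular pairs such that
$n_\phi(a,t)=n_\psi(a,t)$.
\item Either $K_1(A)$ is torsion free, or $\phi$ and $\psi$ induce the same
map $K_0(A;\Z/r)\to K_0(\bM;\Z/r)=\Z/r$ for every $r\ge2$.
\end{enumerate}
These conditions are unchanged if $\psi$ is conjugated by a unitary of $\bM$.
\end{defn}

\begin{lem}\label{iso}
If $\phi$ and $\psi$ are isospectral, then they have the same kernel, and
conditions (1) and (2) of \ref{agree} hold for every chain.
\end{lem}

\begin{proof}
Let $a\in A_+$ and $\ep>0$, and let $(x_n)$ and $(y_n)$ represent $\phi(a)$
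and $\psi(a)$. Then $\lim_\omega\|x_n\|=\lim_\omega\|y_n\|$, and
$\Tr((x_n-2\ep)_+)\le\Tr((y_n-\ep)_+)$ for $\omega$-most $n$. With the
symmetric inequality, this gives (1). By \eqref{thin}, the two counts agree for
every regular pair. Every projection over $A/A_i$ is of the form
$1_{(t,\infty)}(\bar a)$ for such a pair, so (2) holds.
\end{proof}

\section{Absorption lemma}

The first lemma selects the scales which matter for a given finite set.

\begin{lem}\label{approx}
Suppose that $\phi$ is injective. Let $\F\subset A$ be finite and let
$\delta>0$. Then there are a chain, finitely many completely positive maps
$\alpha_s:A\to M_{R_s}$ and $\beta_s:M_{R_s}\to A$, and indices $i(s)$, such
that
$$
\alpha_s(\phi^{-1}(J_{i(s)}))=0,\qquad\beta_s(M_{R_s})\subset A_{i(s)},\qquad
\Big\|a-\sum_s\beta_s\alpha_s(a)\Big\|<\delta\quad(a\in\F).
$$
\end{lem}

\begin{proof}
Let $\mathcal C$ be the set of finite sums of maps $\beta\circ\alpha$, where
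$\alpha:A\to M_R$ and $\beta:M_R\to A_c$ are completely positive and $\alpha$
vanishes on $\phi^{-1}(J_c)$. The scale $c$ may vary from term to term. This
cone is closed under the operations in Theorem \ref{cone}.

Let $a\in A_+$ and $0<2\ep<\|a\|$. Let $(x_n)$ represent $\phi(a)$, and put
$c_n=\rank1_{(\ep,\infty)}(x_n)$. Then $\phi(a)\notin J_c$ and
$(a-2\ep)_+\in A_c$. Choose a state $\alpha$ which vanishes on
$\phi^{-1}(J_c)$ and has $\alpha(a)>0$. The map
$x\mapsto\alpha(x)(a-2\ep)_+$ lies in $\mathcal C$. So Theorem \ref{cone}
applies, and $\mathrm{id}_A$ is approximated on $\F$ by an element of
$\mathcal C$.

Scales whose ratio is bounded above and below define the same ideals, and
$\alpha=0$ if $c\gg k$. After identifying such scales, discarding the zero
terms, and adding the scales $1$ and $k$, we obtain a chain.
\end{proof}

\begin{lem}\label{absorb}
Let $J$ be an ideal of $E$. Let $y\in\bM_+$ commute with $\phi(A)$, and
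suppose that $y\phi(a)\in J$ implies $\phi(a)\in J$. Let $\alpha:A\to M_R$ and
$\beta:M_R\to J$ be completely positive, with $\alpha(\phi^{-1}(J))=0$. Then,
for all finite sets $\F\subset A$ and $S\subset J$ and all $\delta>0$, there
is $W\in J\cap\overline{yE}$ such that
$$
\|W^*\phi(a)W-\beta\alpha(a)\|<\delta\quad(a\in\F),\qquad
\|sW\|<\delta\quad(s\in S).
$$
\end{lem}

\begin{proof}
The maps $A\to J$ for which the conclusion holds, for all $\F$, $S$ and
$\delta$, are closed under point-norm limits. They are also closed under sums:
having found $W_1$ for the first summand, add the elements $W_1^*\phi(a)$,
$a\in\F\cup\F^*$, to $S$ before finding $W_2$.

Put $\bar A=A/\phi^{-1}(J)$. The map $\alpha$ is a limit of sums of
compressions of irreducible representations of $\bar A$. By Kadison's
transitivity theorem, each compression has the form
$a\mapsto(\sigma(a_i^*aa_j))_{i,j}$ with $\sigma$ a pure state of $\bar A$.
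Factoring the Choi matrix of $\beta$ shows that $\beta$ is a sum of maps
$x\mapsto\sum_{i,j}x_{ij}b_i^*b_j$ with $b_i\in J$. So it suffices to treat
$$
a\mapsto\sum_{i,j}\sigma(a_i^*aa_j)\,b_i^*b_j .
$$
Since $J$ has real rank zero, we may assume that $fb_i=b_i$ for a projection
$f\in J$. Let $\eta>0$ be small, and let $\mathcal G$ be the set of elements
$a_i^*aa_j-\sigma(a_i^*aa_j)1$ with $a\in\F$.

By excision \cite{AAP}, there is a positive contraction $h\in A$ such that, in
$\bar A$, it has norm one and $\|hxh\|<\eta$ for $x\in\mathcal G$. By
hypothesis, $y\phi((h-1+\eta)_+)\notin J$. So the hereditary subalgebra
generated by this element contains a projection $e\notin J$. We have
$\|\phi(h)e-e\|\le\eta$. Hence the elements $e\phi(x)e$, $x\in\mathcal G$,
have norm $O(\eta)$ modulo $J$.

Each of the finitely many elements $e\phi(x)e$ and $s\phi(a_j)$ is therefore
within $O(\eta)$ of an element whose rank lies in $G(J)$. In each coordinate,
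intersect the range of $e$ with the kernels of these approximants. This gives
a projection $e'\le e$ with $e'\notin J$ and
$$
\|e'\phi(x)e'\|=O(\eta),\qquad\|s\phi(a_j)e'\|=O(\eta).
$$
Since $\rank e'\notin G(J)$, there is $z\in E$ with $z^*z=f$ and $zz^*\le e'$.
Put $W=\sum_j\phi(a_j)zb_j$. It lies in $J$. It lies in $\overline{yE}$
because $e$ does and $y$ commutes with $\phi(A)$. The required estimates hold
when $\eta$ is small.
\end{proof}

The next lemma matches $\phi$ with $\psi$ at one scale. Condition (3) ensures
that the matched part is large even where the trace is infinite.

\begin{lem}\label{one}
Let $c\le k$ and $c'\gg c$ be scales, and suppose that
$\tau_c\circ\phi=\tau_c\circ\psi$. Then there is a contraction
$w\in\bM\cap J_{c'}$ such that
\begin{enumerate}
\item $w\phi(a)-\psi(a)w\in J_c$ for $a\in A$;
\item $(p-w^*w)\phi(b)\in J_c$ and $(p-ww^*)\psi(b)\in J_c$ for $b\in A_c$;
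\item $w^*w\phi(a)\in J_c$ implies $\phi(a)\in J_c$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix a projection $e\in E$ of rank $c$. Consider the following condition.
\begin{enumerate}
\item[(4)] For each $a$ in a countable dense subset of $A_+$, there is a
contraction $z_a\in E$ with $z_a^*w^*w\phi(a)z_a=\|a+A_c\|\,e$.
\end{enumerate}
It gives $\|w^*w\phi(a)+J_c\|\ge\|a+A_c\|$ for all $a\in A_+$. By (1), the
elements $a$ with $w^*w\phi(a)\in J_c$ form an ideal. By (4) this ideal lies
in $A_c$, and then (2) gives (3). So, by \ref{test}, it is enough to satisfy
finitely many instances of (1), (2) and (4) approximately, with $w\in I_c$.
In this proof $\approx$ denotes an arbitrarily small error in norm.

Let $g\in A_c$ be a small cut-down of an element far out in a quasicentral
approximate unit of $A_c$. There is a projection $f\le p$ in
$I_c\setminus J_c$ which acts as a unit on $\phi(g)$ and $\psi(g)$. Apply
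Theorem \ref{connes} to the unitization of $\overline{gAg}$. It gives a
unitary $w_0\in fEf/fJ_cf$ which conjugates $\phi$ to $\psi$ on
$\overline{gAg}$. Let $w_1\in fEf$ be a contraction which lifts $w_0\phi(g)$.
Modulo $J_c$ we have $w_1^*w_1=\phi(g^2)$, $w_1w_1^*=\psi(g^2)$ and
$$
w_1\phi(a)\approx w_0\phi(g^{1/2}ag^{1/2})=\psi(g^{1/2}ag^{1/2})w_0
\approx\psi(a)w_1 .
$$
So $w_1$ satisfies (1) and (2) approximately. If $A_c=A$, take $w=w_1$ and
$z_a=0$.

Otherwise, let $\pi$ be a faithful unital representation of $A/A_c$. For each
$a$ occurring in (4), choose a unit vector $\xi_a$ with
$\langle\pi(a)\xi_a,\xi_a\rangle\approx\|a+A_c\|$. Choose a finite rank
positive contraction $h$ which almost commutes with the relevant elements of
$\pi(A)$ and almost fixes the $\xi_a$. Let $P$ be a finite rank projection,
of rank $R$, whose range contains the range of $h$ and the $\xi_a$. Identify
$M_R\otimes eEe$ with a corner of $I_c$.

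Apply Lemma \ref{absorb} to $\phi$ and to $\psi$, with $J=I_c$ and $y=p$. It
gives $W,W'\in pI_c$ such that $w_1W\approx0$, $w_1^*W'\approx0$ and
$$
W^*\phi(a)W\approx h^{1/2}\pi(a)h^{1/2}\otimes e\approx W'^*\psi(a)W'
$$
on any prescribed finite set. Expanding the squares of the differences, and
using that $h$ is almost central, we get
$$
\phi(a)W\approx W(P\pi(a)P\otimes e),\qquad
\psi(a)W'\approx W'(P\pi(a)P\otimes e).
$$
So $w_2=W'W^*$ almost intertwines $\phi$ and $\psi$. It almost annihilates the
relevant elements of $\phi(A_c)$ and $\psi(A_c)$. Its support and range are
almost orthogonal to those of $w_1$. Thus $w=w_1+w_2$ is almost a contraction
and satisfies (1) and (2) approximately. Finally, $z_a=W(\xi_a\otimes e)$ is
almost a contraction, $w^*wz_a\approx z_a$, and
$z_a^*\phi(a)z_a\approx\|a+A_c\|e$. This gives (4) approximately.
\end{proof}

\begin{lem}\label{all}
Fix a chain, and suppose that $\tau_i\circ\phi=\tau_i\circ\psi$ for all $i$.
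After conjugating $\psi$ by a unitary of $\bM$, there is $y\in\bM_+$ commuting
with $\phi(A)$ such that, for all $i$,
\begin{enumerate}
\item $\phi(b)-\psi(b)\in J_i$ for $b\in A_i$;
\item $\phi(a)y=\psi(a)y$ for $a\in A$;
\item $y\phi(a)\in J_i$ implies $\phi(a)\in J_i$.
\end{enumerate}
\end{lem}

\begin{proof}
Lemma \ref{one} gives contractions $w_i$ for the scales $c_i$, with
$w_i\in J_{i+1}$ for $i<m$. We define $v_1,\dots,v_m$ in turn. The elements
$v_l$, $l<i$, will lie in $J_i$. By \ref{test}(1), there is a positive
contraction $e\in pJ_ip$ which commutes with $\phi(A)$ and $\psi(A)$ and acts
as a unit on these $v_l$ and on all the elements $w_i\phi(a)-\psi(a)w_i$. Put
$v_i=(p-e)w_i(p-e)$.

Then $v_i-w_i\in J_i$ and $v_i\phi(a)=\psi(a)v_i$. The $v_i$ have orthogonal
supports and orthogonal ranges. So $v=\sum_iv_i$ is a contraction with
$v\phi(a)=\psi(a)v$, and $y=v^*v$ commutes with $\phi(A)$. Since
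$y\ge v_i^*v_i$ and $vv^*\ge v_iv_i^*$, condition (3) holds, and
$(p-y)\phi(b)$ and $(p-vv^*)\psi(b)$ lie in $J_i$ for $b\in A_i$.

Write $v=u|v|$ with $u\in\bM$ unitary, and replace $\psi$ by
$u^*\psi(\cdot)u$. Now $\psi(a)|v|=|v|\phi(a)=\phi(a)|v|$, which gives (2).
For $b\in A_i$ we have $\phi(b)\equiv\phi(b)y=\psi(b)y\equiv\psi(b)$ modulo
$J_i$.
\end{proof}

\section{Approximate unitary equivalence}

In this section we assume that every quotient of $A$ satisfies the UCT. We
first obtain an equivalence after adding a homomorphism. The unitary will be
trivial on $y$, and of controlled rank on each added summand.

\begin{lem}\label{descent}
Suppose that $\phi$ is injective and that $\psi$ agrees with $\phi$ along a
chain. Suppose that $\phi$, $\psi$ and $y$ satisfy the conclusions of Lemma
\ref{all}. Then there are homomorphisms $\theta_l:A\to\fM$, $1\le l<m$, and a
unitary $u\in1+E$ with the following properties. The ranges of the $\theta_l$
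are orthogonal to each other and to $p$, and $\theta_l(A_l)=0$. With
$\theta=\sum_l\theta_l$,
$$
u(\psi+\theta)(a)u^*=(\phi+\theta)(a)\quad(a\in A),
$$
and
\begin{equation}\label{support}
uy=y,\qquad (u-1)\theta_l(1)\in J_{l+1},\qquad\theta_l(1)(u-1)\in J_{l+1}.
\end{equation}
\end{lem}

\begin{proof}
We descend along the chain. Let $i<m$. Suppose that $\theta_l$ has been
defined for $l>i$, together with a unitary $u\in1+E$ satisfying
\eqref{support} for these $l$. Put
$$
\Phi=\phi+\sum_{l>i}\theta_l,\qquad
\Psi=\Ad u\circ\Big(\psi+\sum_{l>i}\theta_l\Big),\qquad\Delta=\Psi-\Phi,
$$
and suppose that
\begin{equation}\label{ind}
\Delta(A)\subset J_{i+1},\qquad\Delta(A_l)\subset J_l\quad(l\le i).
\end{equation}
For $i=m-1$ this holds with $u=1$, by Lemma \ref{all}(1). We will construct
$\theta_i$ and modify $u$ so that $J_{i+1}$ can be replaced by $J_i$ in
\eqref{ind}. Since $J_1=0$, this proves the lemma.

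\emph{A class in $KK$.} Let
$$
D=\{x\in J_{i+1}:\ x\Phi(A_i)=\Phi(A_i)x=0,\ xy=yx=0\}.
$$
This is a hereditary subalgebra of $J_{i+1}$, invariant under multiplication
by $\Phi(A)$. It is full, because it contains the corner of $J_{i+1}$ cut by
the complement of $p$ in the original space $\mathcal H$. So its image
$\bar D$ in $J_{i+1}/J_i$ has
$$
K_0(\bar D)=G_{i+1}/G_i,\qquad K_1(\bar D)=0 .
$$

We claim that $\Delta(A)\subset D+J_i$. Since $uy=y$, Lemma \ref{all}(2) gives
$\Delta(a)y=y\Delta(a)=0$. For $b\in A_i$,
$$
\Delta(a)\Phi(b)=\Delta(ab)-\Psi(a)\Delta(b)\in J_i,
$$
and likewise $\Phi(b)\Delta(a)\in J_i$. By \ref{test}(1), choose $e\in J_i$
which commutes with $\Phi(A)$ and $y$ and acts as a unit on all these
products. Then $(1-e)\Delta(a)(1-e)\in D$, which proves the claim.

Thus $\Psi$ and $\Phi$ induce homomorphisms from $C=A/A_i$ to $M(\bar D)$
whose difference takes values in $\bar D$. They define a class
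$\kappa\in KK(C,\bar D)$.

\emph{The class is zero.} Let $(a,t)$ be $i$-regular, and put
$Q=1_{(t,\infty)}(\bar a)$. Take $f_j$ as in \eqref{ramp}, with the
neighbourhoods of $t$ disjoint from the spectrum of $\bar a$. All the $f_j(a)$
lift $Q$. Omitting matrix amplifications, put
$$
\chi_\Phi=\chi_\phi+\sum_{l>i}\theta_l(Q),\qquad
\chi_\Psi=u\Big(\chi_\psi+\sum_{l>i}\theta_l(Q)\Big)u^* .
$$
These projections are the limits of $\Phi(f_j(a))$ and $\Psi(f_j(a))$ in
$\|\cdot\|_{c_i}$. Since $f_j(a)-f_1(a)$ is a matrix over $A_i$, passing to
the limit gives, modulo $J_i$,
$$
\chi_\Psi-\chi_\Phi=\Delta(f_1(a)),\qquad
(\chi_\Phi-\Phi(f_1(a)))D=0 .
$$
So $\chi_\Psi$ and $\chi_\Phi$ differ by an element of $\bar D$, and they act
on $\bar D$ as $\Psi(Q)$ and $\Phi(Q)$ do. Hence $\kappa_0[Q]$ is the relative
class of these two projections. Since $u\in1+E$, its image under the injection
$K_0(\bar D)\to K_0(E/J_i)=\sZ/G_i$ is $n_\psi(a,t)-n_\phi(a,t)$. By
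\ref{agree}(2), $\kappa$ vanishes on $K_0(C)$.

If $i>1$, then $K_0(\bar D)$ is divisible, and $\kappa=0$ by \ref{uct}.

Let $i=1$. The ideal $A_1$ is an algebra of compact operators, since $\phi$ is
injective. So $K_1(A_1)=0$ and $K_0(A_1)$ is torsion free. By the six-term
sequence, $K_1(A)\to K_1(C)$ is an isomorphism on torsion subgroups. By the
Bockstein sequence, $K_0(C;\Z/r)$ is therefore generated by the images of
$K_0(C)$ and $K_0(A;\Z/r)$. If $K_1(A)$ is torsion free, the first image
suffices. On the second image, $\kappa$ is given by $\psi_*-\phi_*$, under the
isomorphism
$$
K_0(D;\Z/r)=G_2/rG_2\cong K_0(E;\Z/r).
$$
By \ref{agree}(3), $\kappa$ vanishes on $K_0(C;\Z/r)$ for all $r$. So $\kappa$
is a pure extension of $K_1(C)$ by $G_2$, and $\kappa=0$ by \ref{test}(2).

\emph{The new unitary.} The class $\kappa$ already vanishes over a separable
subalgebra $D_0\subset\bar D$ which contains the image of $\Delta(A)$ and is
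invariant under $\Phi(A)$. Apply Theorem \ref{stable}. Replace $\mathcal H$ by
$\mathcal H\otimes(\C\oplus\ell^2)$, put $\theta_i=1\otimes\pi$ on the new
summand, and extend $u$ by the identity.

Define $D'$ in the same way as $D$, with $\Phi+\theta_i$ in place of $\Phi$.
Since $\theta_i(A_i)=0$, we have $D\otimes\K(\C\oplus\ell^2)\subset D'$. The
algebra $D'$ has stable rank one. So the unitaries given by Theorem
\ref{stable} lift to unitaries in $1+D'$. By \ref{test}, there is a unitary
$u'\in1+D'$ with
$$
u'(\Psi+\theta_i)(a)u'^*-(\Phi+\theta_i)(a)\in J_i\quad(a\in A).
$$
For $b\in A_l$ with $l<i$, the unitary $u'$ commutes with $\Phi(b)$. So the
left side is then $u'\Delta(b)u'^*$, which lies in $J_l$. Finally, $u'y=y$ and
$u'-1\in J_{i+1}$, so $u'u$ satisfies \eqref{support} for all $l\ge i$.
\end{proof}

\begin{lem}\label{finite}
Suppose that $\phi$ is injective. For every finite set $\F\subset A$ and every
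$\ep>0$ there is a chain with the following property. If $\psi$ agrees with
$\phi$ along this chain, then there is a unitary $v\in\bM$ such that
$$
\|v\psi(a)v^*-\phi(a)\|<\ep\quad\text{for all } a\in\F .
$$
\end{lem}

\begin{proof}
We may assume that $\F$ is a self-adjoint set of contractions containing $1$.
Put $\F'=\F\cup\{a^*a:a\in\F\}$. Apply Lemma \ref{approx} to $\F'$ and a small
$\delta>0$. This fixes the chain. In this proof, $\approx$ denotes an error
bounded by a universal function of $\delta$ which tends to $0$ with $\delta$.

Let $\psi$ agree with $\phi$ along the chain. Apply Lemmas \ref{all} and
\ref{descent}, and put $q=\theta(1)$. The unitary $u$ commutes with $p+q$. We
cut down by this projection and write $1=p+q$.

By \eqref{support} and \ref{test}(1), there are positive contractions
$e_l\in\theta_l(1)J_{l+1}\theta_l(1)$, commuting with $\theta_l(A)$, such that
$e=\sum_le_l$ satisfies
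$$
e(u-1)=q(u-1),\qquad(u-1)e=(u-1)q .
$$
The map $\eta(a)=e\theta(a)$ is completely positive and contractive. Moreover
$\eta(A_i)\subset J_i$ for every $i$. Indeed, $\theta_l$ vanishes on $A_i$ for
$l\ge i$, while $e_l\in J_i$ for $l<i$.

So $\eta\beta_s$ takes values in $J_{i(s)}$. By Lemma \ref{all}(3), we may
apply Lemma \ref{absorb} to $\alpha_s$ and $\eta\beta_s$, with the element
$y$. Do this in order of increasing $i(s)$. The elements $W_{s'}$ already
chosen then lie in $J_{i(s)}$, so we may put $W_{s'}^*\phi(\F')$ into $S$.
Taking the tolerances small enough, $W=\sum_sW_sq\in\overline{yE}$ satisfies
$$
W^*\phi(a)W\approx\sum_s\eta\beta_s\alpha_s(a)\approx e\theta(a)\quad(a\in\F').
$$
In particular $W^*W\approx e$. Expanding the square, we get
$\phi(a)W\approx W\theta(a)$ for $a\in\F$. Since $W\in\overline{yE}$, we also
have $\psi(a)W=\phi(a)W$ and $(u-1)W=0$.

Put $X=p+W$ and
$$
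v_0=p+X(u-1)X^*\in\bM .
$$
We have
$$
(u-1)X^*X(u-1)^*=(u-1)(p+W^*W)(u-1)^*\approx(u-1)(u-1)^* .
$$
Since $u$ is unitary, it follows that $v_0v_0^*\approx p$. So $v_0\approx v$
for a unitary $v\in\bM$.

For $a\in\F$ we have $\phi(a)X\approx X(\phi+\theta)(a)$ and
$\psi(a)X\approx X(\psi+\theta)(a)$. Also
$$
(\phi+\theta)(a)(u-1)-(u-1)(\psi+\theta)(a)=\psi(a)-\phi(a).
$$
Since $Xp=p$, we conclude that
$$
\phi(a)v_0-v_0\psi(a)\approx\phi(a)-\psi(a)+X(\psi(a)-\phi(a))X^*=0 .
$$
It remains to choose $\delta$ small enough.
\end{proof}

\begin{thm}\label{main}
Let $A$ be a unital separable nuclear C*-algebra all of whose quotients
satisfy the UCT. Two unital homomorphisms
$\phi,\psi:A\to\prod_\omega M_{k_n}$ are unitarily equivalent if and only if
they are isospectral and induce the same maps
$$
K_0(A/\ker\phi;\Z/r)\to\Z/r,\qquad r\ge2 .
$$
If $K_1(A/\ker\phi)$ is torsion free, they are unitarily equivalent if and
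only if they are isospectral.
\end{thm}

\begin{proof}
The conditions are clearly necessary. For the converse, Lemma \ref{iso} shows
that the kernels are equal, so we may assume that both maps are injective. By
the same lemma, $\psi$ agrees with $\phi$ along every chain. By Lemma
\ref{finite}, the maps are approximately unitarily equivalent. By \ref{test},
they are unitarily equivalent.
\end{proof}

\begin{cor}\label{epsdelta}
Let $A$ be as in Theorem \ref{main}, and suppose that every quotient of $A$
has torsion free $K_1$. For every finite set $\F\subset A$ and every $\ep>0$,
there are $\delta>0$, a finite set $\mathcal G\subset A$, and a finite set
$\mathcal S$ of self-adjoint matrices over $A$, with the following property.

Let $k\ge1$ be any integer. Let $\phi,\psi:A\to M_k$ be unital completely
positive maps which are multiplicative to within $\delta$ on $\mathcal G$, and
suppose that
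$$
|\lambda_j(\phi(a))-\lambda_j(\psi(a))|<\delta
\quad\text{for all } a\in\mathcal S\text{ and all } j .
$$
Then there is a unitary $u\in M_k$ with $\|u\psi(a)u^*-\phi(a)\|<\ep$ for all
$a\in\F$.
\end{cor}

\begin{proof}
Otherwise, take counterexamples with $\delta\to0$ and with $\mathcal G$ and
$\mathcal S$ increasing to dense sets. They define isospectral homomorphisms
into an ultraproduct which are not unitarily equivalent.
\end{proof}

\section{The equivalence classes which contain homomorphisms}

Let $X$ be a compact metric space and let $\phi:C(X)\to\bM$ be a unital
homomorphism. We say that $\phi$ \emph{lifts} if it is represented by a
sequence of unital homomorphisms $C(X)\to M_{k_n}$. The maps which lift are
closed under unitary conjugation and, by \ref{test}, under point-norm limits.

Write $C(X)/\ker\phi=C(Y)$ with $Y\subset X$ closed, and regard $\phi$ as an
injective map on $C(Y)$. If $k$ is finite, $\phi$ lifts trivially. So we
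assume that $k$ is infinite.

\begin{NN}\label{sets}
Fix a chain. Define closed sets $Y_i$ and $Z_i$ by
$$
\phi^{-1}(I_i)=C_0(Y\setminus Y_i),\qquad\phi^{-1}(J_i)=C_0(Y\setminus Z_i).
$$
Then $Y=Z_1\supset Y_1\supset Z_2\supset\dots\supset Z_m\supset Y_m=\emptyset$.
On $Y\setminus Y_i$, the trace $\tau_i\circ\phi$ is a Radon measure $\mu_i$
with support $Z_i\setminus Y_i$. The trace is infinite on positive functions
which do not vanish on $Y_i$.

Call a Borel set $O\subset Y$ \emph{$i$-regular} if $\partial O$ is disjoint
from $Y_i$ and $\mu_i(\partial O)=0$. These sets form an algebra. For such a
set, take continuous $f_j:Y\to[0,1]$ equal to $1_O$ outside shrinking
neighbourhoods of $\partial O$. For large $j$ the differences of the
$\phi(f_j)$ lie in one corner $fEf$ with $f\in I_i$. By \ref{scale}, the
$\phi(f_j)$ converge in $\|\cdot\|_{c_i}$ to a projection modulo $J_i$. Denote
its rank by $n_\phi(O)\in\sZ/G_i$. The following properties are immediate from
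the construction.
\begin{enumerate}
\item $n_\phi$ is additive on disjoint sets.
\item If $O\cap Y_i=\emptyset$, then $n_\phi(O)$ is the class of
$\lfloor\mu_i(O)c_i\rfloor$. Otherwise it exceeds every finite multiple of
$c_i$.
\item For a scalar $i$-regular pair $(g,t)$, we have
$n_\phi(g,t)=n_\phi(\{g>t\})$.
\item If $i<m$, an $i$-regular set is $(i+1)$-regular, and its two counts
agree modulo $G_{i+1}$.
\end{enumerate}

A \emph{configuration} $\psi$ is a sequence of finite lists of points of $Y$,
with repetitions allowed. Point evaluations turn it into a homomorphism
$C(Y)\to E$, also denoted by $\psi$. Let $\#\psi(O)\in\sZ$ be the number of
its points which lie in $O$.
\end{NN}

\begin{lem}\label{config}
For every chain there is a configuration $\psi$ with exactly $k$ points such
that, for all $i$,
\begin{equation}\label{match}
\tau_i\circ\psi=\tau_i\circ\phi,\qquad
\#\psi(O)\equiv n_\phi(O)\pmod{G_i}\quad\text{for every $i$-regular set } O .
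\end{equation}
\end{lem}

\begin{proof}
By downward induction on $i$, we construct a configuration in $Z_i$ which
satisfies \eqref{match} for all indices $l\ge i$. For $i=m$, take $k_n$ points
of $Z_m$ whose empirical measures converge to $\mu_m$.

Suppose that $\psi'$ has been constructed for $i+1$. We will add and remove a
number of points which lies in $G_{i+1}$. This preserves \eqref{match} for all
larger indices. We impose the following countably many conditions on the new
configuration $\psi$ in $Z_i$.
\begin{enumerate}
\item[(a)] The sum of $f$ over the points of $\psi$, divided by $c_i$, has
limit $\int f\,d\mu_i$, for $f$ in a countable dense subset of
$C_c(Y\setminus Y_i)$.
\item[(b)] $\#\psi(B)\ge Lc_i$, for every $L\in\mathbb N$ and every set $B$
in a countable base of $Y$ which meets $Y_i$.
\item[(c)] $\#\psi(O)\equiv n_\phi(O)$ modulo $G_i$, for one $i$-regular set
$O$ above each clopen subset $O\cap Y_i$ of $Y_i$.
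\end{enumerate}
These conditions imply \eqref{match} for $i$. Indeed, (a) and (b) give the
equality of traces. Condition (a) gives the congruence for regular sets which
miss $Y_i$. Any regular set differs from one in (c) by such sets. By
\ref{test}, it suffices to satisfy finitely many of the conditions.

Choose a regular neighbourhood of $Y_i$ whose closure misses the supports of
the functions in (a) and the boundaries of the sets in (c). Cut it into pieces
by the sets in (c). Let $O_1,\dots,O_s$ be the pieces which meet $Y_i$, and
let $O_0$ be the complement of their union. All these sets are $i$-regular.

The configuration $\psi'$ has no points in $O_0$, since $Z_{i+1}\subset Y_i$.
Add points of $O_0\cap Z_i$ whose counting measures, divided by $c_i$,
converge to $\mu_i|_{O_0}$. For $i=1$, use the finitely many atoms of $\mu_1$
in $O_0$ with their multiplicities. This gives (a). Next, add a finite
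multiple of $c_i$ points of $Y_i$ to obtain (b).

It remains to adjust the number of points in each $O_j$, $j\ge1$, to a
representative of $n_\phi(O_j)$. By the inductive hypothesis and
\ref{sets}(4), the required change lies in $G_{i+1}$. If it is positive, add
points of $O_j\cap Y_i$.

Suppose that the change is negative. Then $O_j$ meets $Z_{i+1}$. For otherwise
$O_j$ would contain only a finite multiple of $c_i$ points so far, contrary to
\ref{sets}(2). So $O_j$ is a neighbourhood of a point of $Z_{i+1}$. Since
$\tau_{i+1}\circ\psi'=\tau_{i+1}\circ\phi$, it follows that
$\#\psi'(O_j)\notin G_{i+1}$. Thus there are enough points of $\psi'$ in $O_j$
to remove. These adjustments preserve (a) and (b), and (c) follows from
additivity.

This completes the induction. For $i=1$ and $O=Y$, condition \eqref{match}
says that $\psi$ has exactly $k$ points.
\end{proof}

\begin{defn}\label{balanced}
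A self-adjoint $f\in M_{2N}(C(X))$ is \emph{balanced} if $f(x)$ is unitarily
equivalent to $-f(x)$ for every $x\in X$. Let $(x_n)$ represent $\phi(f)$. We
say that $\phi$ \emph{respects} $f$ if
$$
\lim_\omega\lambda_{Nk_n}(x_n)\le0\le\lim_\omega\lambda_{Nk_n+1}(x_n).
$$
If $\phi$ respects $f$ and $(f,0)$ is $i$-regular, then \eqref{thin} gives
\begin{equation}\label{half}
n_\phi(f,0)\equiv Nk\pmod{G_i}.
\end{equation}
\end{defn}

\begin{thm}\label{comm}
Let $X$ be a compact metric space, and let
$\phi:C(X)\to\prod_\omega M_{k_n}$ be a unital homomorphism with
$C(X)/\ker\phi=C(Y)$. Then $\phi$ lifts if and only if
\begin{enumerate}
\item $\phi$ respects every balanced matrix over $C(X)$, and
\item for each $r\ge2$, the map $\phi_*:K_0(C(Y);\Z/r)\to\Z/r$ vanishes on
every class which is annihilated by all point evaluations of $C(Y)$.
\end{enumerate}
Condition (2) may be omitted if $K^1(Y)$ is torsion free.
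\end{thm}

\begin{proof}
Suppose that $\phi$ lifts. A direct sum of point evaluations sends a balanced
$f$ to a matrix with symmetric spectrum, so (1) holds. The points which occur
tend to $Y$ along $\omega$, so they may be moved into $Y$. This gives (2).

Conversely, fix a finite subset of $C(Y)$ and a tolerance. Take the chain
given by Lemma \ref{finite} and the configuration $\psi$ given by Lemma
\ref{config}. We regard $\psi$ as a unital homomorphism into $\bM$, and it
lifts. It suffices to show that $\psi$ agrees with $\phi$ along the chain.
Condition \ref{agree}(1) is part of \eqref{match}.

Let $Q\in M_N(C(Y_i))$ be a projection. Let $Q_0$ be a diagonal projection
with the same rank at each point. Extend both to projections of equal rank on
a neighbourhood of $Y_i$ in $X$, keeping $Q_0$ diagonal. Let $g:X\to[0,1]$ be
continuous, supported in this neighbourhood, and equal to $1$ on $Y_i$. Put
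$a=gQ$ and $a_0=gQ_0$. Choose $t\in(0,1)$ such that $(a,t)$ and $(a_0,t)$ are
$i$-regular.

The matrix $f=(a-t)\oplus(t-a_0)$ is balanced, and
$$
n_\phi(f,0)=n_\phi(a,t)+Nk-n_\phi(a_0,t).
$$
By (1) and \eqref{half}, $n_\phi(a,t)=n_\phi(a_0,t)$. The same equality holds
for $\psi$, because $a(x)$ and $a_0(x)$ are unitarily equivalent for each $x$.
Since $a_0$ is diagonal, \eqref{match} gives $n_\phi(a_0,t)=n_\psi(a_0,t)$.
Hence $n_\phi(a,t)=n_\psi(a,t)$, which proves \ref{agree}(2).

Finally, the point evaluations of a class in $K_0(C(Y);\Z/r)$ form a locally
constant function on $Y$. So the class is the sum of a class as in (2) and a
combination of characteristic functions of clopen sets. Both $\phi_*$ and
$\psi_*$ vanish on the first summand. They agree on the second, by
\eqref{match} with $i=1$. This proves \ref{agree}(3). If $K^1(Y)$ is torsion
free, that condition holds by definition.
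\end{proof}

\begin{rem}
A sequence of $d$-tuples of self-adjoint contractions whose commutators tend
to zero defines a homomorphism $C([-1,1]^d)\to\bM$. The homomorphism lifts
exactly when the distance from these tuples to the commuting tuples tends to
zero along $\omega$. So Theorem \ref{comm} lists all the obstructions, for
every $d$. The torus $\mathbb T^d$ gives the same result for unitaries.

For compact $Y\subset\R^4$, the group $K^1(Y)$ is an extension involving only
$\check H^1(Y)$ and $\check H^3(Y)$. The first is torsion free, and the second
is free by Alexander duality. Thus condition (2) is not needed for $d\le4$.
\end{rem}

For three matrices, one family of balanced functions suffices. Recall the
number $\gamma(H)$ from \eqref{gamma}.

\begin{thm}\label{three}
For every $\ep>0$ there is $\delta>0$ with the following property. Let $k\ge1$
be any integer, and let $H_1,H_2,H_3\in M_k$ be self-adjoint contractions with
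$$
\|H_iH_j-H_jH_i\|<\delta\quad(1\le i,j\le3)\qquad\text{and}\qquad
\gamma(H)<\delta .
$$
Then there are commuting self-adjoint $H_1',H_2',H_3'\in M_k$ with
$\|H_j-H_j'\|<\ep$ for $j=1,2,3$.

Conversely, $\gamma(H)\le3\max_j\|H_j-H_j'\|$ for every commuting self-adjoint
triple $H'$.
\end{thm}

\begin{proof}
For a commuting triple, each $L_x$ has symmetric spectrum. So the last
statement follows from Weyl's inequality.

Suppose that the first statement fails for some $\ep$. A sequence of
counterexamples with $\delta\to0$ defines a homomorphism
$\phi:C([-1,1]^3)\to\bM$ which does not lift. For $x\in\R^3$, the function
$$
\ell_x(z)=\sum_j(z_j-x_j)\sigma_j
$$
is balanced, with eigenvalues $\pm|z-x|$. The localizers $L_x$ of the
counterexamples represent $\phi(\ell_x)$. Since $\gamma\to0$, the map $\phi$
respects every $\ell_x$.

Fix a chain, and take $\psi$ as in Lemma \ref{config}. By Lemma \ref{finite},
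we reach a contradiction if $\psi$ agrees with $\phi$ along the chain.

Let $Y'\subset\R^3$ be compact. It is an inverse limit of polyhedra which are
homotopy equivalent to two-dimensional complexes. Hence
$K^1(Y')=\check H^1(Y')$ is torsion free, and rank and first Chern class
identify $K^0(Y')$ with $\check H^0(Y')\oplus\check H^2(Y')$. Choose one point
$x$ in each component of $\R^3\setminus Y'$. By Alexander duality, the maps
$z\mapsto(z-x)/|z-x|$ from $Y'$ to $S^2$ give generators of $\check H^2(Y')$.
The pull-back of the Hopf bundle under such a map is the positive spectral
projection of $\ell_x$. So $K^0(Y')$ is generated by these projections and the
characteristic functions of clopen sets.

Taking $Y'=Y$ gives \ref{agree}(3). Now take $Y'=Y_i$, and choose the points
$x$ so that they are not atoms of $\mu_i$. Then $(\ell_x,0)$ is $i$-regular,
and \eqref{half} gives
$$
n_\phi(\ell_x,0)\equiv k\equiv n_\psi(\ell_x,0)\pmod{G_i}.
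$$
The counts for clopen subsets of $Y_i$ agree by \eqref{match}. This proves
\ref{agree}(2). Condition \ref{agree}(1) is again part of \eqref{match}.
\end{proof}

\begin{rem}\label{example}
It is not enough that the signature of $L_x$ vanish wherever $L_x$ has a
sizeable gap at $0$. Examples of the following kind go back to \cite{GL}.

Let $S_1,S_2,S_3\in M_{2j+1}$ be the spin $j$ matrices divided by $j$. Their
commutators have norm at most $1/j$, and $\sum_lS_l\otimes\sigma_l$ has the
eigenvalue $1$ with multiplicity $2j+2$. Take $s$ copies of this triple, and
add a commuting triple of size $r<s$ whose joint spectrum is $1/j$-dense in
$[-1,1]^3$. As $j\to\infty$, we obtain an injective homomorphism from
$C([-1,1]^3)$. Its $K$-theory is that of a sum of point evaluations, since the
cube is contractible, and $L_x$ has an eigenvalue near $0$ for every $x$ in
the cube. However, the size is $k=s(2j+1)+r$, and $L_0$ has the eigenvalue $1$
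with multiplicity at least $k+s-r>k$. So $\gamma(H)\ge1$, and the triple has
distance at least $1/3$ from every commuting one.
\end{rem}

\begin{rem}
The arguments give no estimate for $\delta$ in Corollary \ref{epsdelta} or
Theorem \ref{three}. The UCT is used only in Lemma \ref{descent}, for the
algebras $A/A_i$. For noncommutative $A$, Theorem \ref{main} reduces the
lifting problem to that of matching the invariant by finite dimensional
representations. We have solved that problem here only for $A=C(X)$.
\end{rem}

\end{document}
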